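# Higher Finiteness Properties for Sequences of Elementary Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a finitely generated commutative ring and let $n\ge \max(3k,\,k+\dim R+1)$. We prove that the elementary group $E_n(R)$ is of type $F_k$ if and only if $K_2(R),\dots,K_k(R)$ are finitely generated. In particular $SL_n(\mathbf Z[t])$ is of type $F_{\lfloor n/3\rfloor}$, and the finiteness length of $SL_n(\mathbf Z[t_1,\dots,t_d])$ tends to infinity with $n$. The proof is a stability argument for unipotent groups.

## 1. Introduction

A group is of *type $F_k$* if it has a classifying space with finite $k$-skeleton. Type $F_1$ is finite generation and type $F_2$ is finite presentability. The homological analogue is type $FP_k$. The supremum of the $k$ for which a group is of type $F_k$ is its *finiteness length*.

These properties are understood for arithmetic groups. For instance, $SL_n(\mathbf F_q[t])$ has finiteness length $n-2$ [BKW]. Much less is known over rings of higher dimension. The group $SL_n(\mathbf Z[t])$ is finitely generated for $n\ge3$ [Su1] and finitely presented for large $n$ [RS, KM], while Bux, Mohammadi and Wortman showed that it is not of type $FP_{n-1}$ [BMW]. This leaves open whether its finiteness length grows with $n$ at all. To our knowledge, $SL_n(\mathbf Z[t])$ was not known to be of type $F_3$ for any $n\geq 2$, and neither was $SL_n(\mathbf F_q[s,t])$.

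We approach this question through an idea from representation stability [PSS, Lau]. The homology of the unitriangular groups in a fixed degree is generated on boundedly many indices, so the remaining indices act as padding. We use operators that copy a column into the padding to show that matrix entries of high degree contribute no new homology. This gives a criterion for every finitely generated commutative ring.

**Theorem 1.1.** *Let $R$ be a finitely generated commutative ring, let $k\ge1$, and let $n\ge\max(3k,\,k+\dim R+1)$. The following are equivalent.*

1. *$E_n(R)$ is of type $F_k$.*
2. *$E_n(R)$ is of type $FP_k$.*
3. *$K_i(R)$ is finitely generated for $2\le i\le k$.*

The main step needs no hypothesis on $K$-theory or dimension. It concerns the Volodin space $V_n(R)$, which is assembled from the cosets of the unitriangular subgroups of $E_n(R)$.

**Theorem 1.2.** *If $R$ is a finitely generated commutative ring and $n\ge3k$, then the chain complex of $V_n(R)$ is of type $FP_k$ over $\mathbf Z[E_n(R)]$.*

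In Section 7 we deduce the following applications.

**Corollary 1.3.** *For $n\ge3$, the finiteness length of $SL_n(\mathbf Z[t])$ lies between $\lfloor n/3\rfloor$ and $n-2$.*

The upper bound is that of [BMW]. So the growth is linear, although we do not determine the exact value.

**Corollary 1.4.** *Let $R$ be a polynomial or Laurent polynomial ring in $d$ variables over $\mathbf Z$ or $\mathbf F_q$. If $n\ge\max(3k,\,k+d+2)$, then $SL_n(R)$ is of type $F_k$. In particular, every subgroup of finite index has finitely generated integral homology in degrees at most $k$.*

**Corollary 1.5.** *Let $R$ be a finitely generated commutative ring. If $K_i(R)$ is finitely generated for all $i\ge2$, then the finiteness length of $E_n(R)$ tends to infinity. Otherwise it equals $i-1$ for all large $n$, where $i\ge2$ is the first degree in which finite generation fails.*

Bass's conjecture predicts the first alternative when $R$ is regular. In degrees at least two, that conjecture is therefore equivalent to a statement about finiteness lengths.

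### 1.1 Outline of Argument

Most of the work takes place over a free associative ring.

1. We cover the Volodin space using unipotent groups indexed by *patterns*. Homology in degree $k$ comes from patterns involving at most $2k$ indices (Lemma 3.1).
2. We filter by the length of the words in a pattern, and pad patterns with unused indices. Each padding index makes one more relative homology group vanish (Theorem 4.2).
3. With $2k$ active indices and $k$ padding indices, the filtration has no relative homology in degree $k$ beyond its first step (Theorem 5.1).
4. A simplicial resolution transfers this to commutative rings (Section 6).
5. Suslin's stability theorem relates the homology of $V_n(R)$ to $K$-theory, which gives Theorem 1.1 (Section 7).

### 1.2 Relation to Previous Work

- Putman, Sam and Snowden [PSS] proved that the homology of unitriangular groups is finitely generated under order preserving injections, when the additive group of the ring is finitely generated. Laudone [Lau] studies this tower through $0$-Hecke operators that duplicate rows and columns. These papers suggested Lemma 3.1, and the operators of Lemma 4.3 resemble Laudone's. We only copy columns whose rows vanish, and we quote no theorem from either paper.
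- The case $k\le 2$ of Theorem 1.1 follows from the finite presentations of Steinberg groups due to Rehmann–Soulé [RS] and Krstić–McCool [KM]. Shortening an entry by writing it as a commutator through a spare index is the basic move in that work.
- Coset complexes of unipotent groups were studied by Abels and Holz [AH]. The complexes of Section 4 are analogues, over a free ring, of hemisphere complexes in spherical buildings [Sch].

### 1.3 Conventions

Rings are associative and unital, $\dim$ is Krull dimension, and $e_{ij}$ is a matrix unit. We write $[n]=\{1,\dots,n\}$. Chains are integral and unnormalized. A nonempty space is *$m$-acyclic* if its reduced homology vanishes in degrees at most $m$.

## 2. Background

### 2.1 Finiteness Conditions

Let $G$ be a group. A nonnegatively graded complex $C$ of $\mathbf ZG$-modules is of *type $FP_k$* if it receives a chain map from a bounded complex of finitely generated projectives whose cone has no homology in degrees at most $k$. For a module in degree zero this is the usual notion, and $G$ is of type $FP_k$ when $\mathbf Z$ is.

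We use the following standard facts about this condition, which is also called pseudo-coherence [SGA6, Exp. I]. It is preserved by quasi-isomorphisms and by derived extension of scalars. If $C$ is $FP_k$ and has no homology below degree $k$, then $H_k(C)$ is a finitely generated module. In an exact triangle $C'\to C\to C''$:

- if $C'$ and $C''$ are $FP_k$, then $C$ is $FP_k$;
- if $C'$ is $FP_{k-1}$ and $C$ is $FP_k$, then $C''$ is $FP_k$;
- if $C$ and $C''$ are $FP_k$, then $C'$ is $FP_{k-1}$.

Finitely generated nilpotent groups are of type $FP_k$ for every $k$. A finitely presented group of type $FP_k$ is of type $F_k$ [Bro, Ch. VIII].

**Lemma 2.1.** *If $G$ is of type $FP_k$, then so is every $\mathbf ZG$-module $L$ that is finitely generated as an abelian group.*

*Proof.* Take a free resolution of $\mathbf Z$ that has finite rank through degree $k$, and tensor it with $L$. This resolves $L$. Through degree $k$ its terms are finite sums of the module induced from the abelian group $L$, and this module has a finite free resolution. ∎

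### 2.2 Volodin Spaces

For a strict partial order $\prec$ on $[n]$, let $U_\prec(R)$ be the group of matrices $1+\sum_{i\prec j}a_{ij}e_{ij}$. The *Volodin space* $V_n(R)$ is the simplicial set whose $p$-simplices are the tuples $(g_0,\dots,g_p)$ in $E_n(R)$ such that all $g_0^{-1}g_a$ lie in a common $U_\prec(R)$. It is connected, and $E_n(R)$ acts freely on it by left multiplication. Let $V_\infty(R)$ be the union over $n$.

We need two theorems of Suslin.

- The quotient $E(R)\backslash V_\infty(R)$ is the homotopy fibre of $BE(R)\to BE(R)^+$ [Su2]. Hence $V_\infty(R)\simeq\Omega BE(R)^+$ and $\pi_{i-1}V_\infty(R)=K_i(R)$ for $i\ge2$. Since $BE(R)^+$ is simply connected, $E(R)$ acts trivially on $H_*(V_\infty(R))$.
- The map $\pi_{i-1}V_n(R)\to\pi_{i-1}V_{n+1}(R)$ is bijective for $n\ge \operatorname{sr}(R)+i$, where $\operatorname{sr}$ is the stable rank. For $n\geq 3$, the group $\pi_1V_n(R)$ is the kernel of the map $St_n(R)\to E_n(R)$ from the Steinberg group [Su3].

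For commutative noetherian rings, $\operatorname{sr}(R)\le\dim R+1$ by Bass's theorem.

## 3. Patterns

In Sections 3–5, let $\Lambda=\mathbf Z\langle\mathcal X\rangle$ be the free ring on a finite alphabet $\mathcal X$, and put $G=E_n(\Lambda)$.

An *arrow* from $i$ to $j$ is a matrix $we_{ij}$, where $i\ne j$ and $w$ is a word, possibly empty. Its *length* is $|w|$. A *pattern* is a finite set $A$ of arrows containing every nonzero product of two of its members. Its *vertices* are the endpoints of its arrows.

A pattern has no directed cycles, so its span $\mathbf ZA$ is a nilpotent ring without unit. Therefore
$$U_A=1+\mathbf ZA$$
is a finitely generated nilpotent subgroup of some $U_\prec(\Lambda)$. Conversely, every finite subset of $U_\prec(\Lambda)$ lies in some $U_A$. These definitions make sense on any finite index set.

Since $U_A\cap U_B=U_{A\cap B}$, each simplex $\sigma=(g_0,\dots,g_p)$ of $V_n(\Lambda)$ has a smallest pattern $A(\sigma)$ whose group contains all $g_0^{-1}g_a$. A *family* is a set of patterns closed under taking subpatterns. For a family $\mathcal A$, let $V(\mathcal A)$ consist of the simplices with $A(\sigma)\in\mathcal A$.

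We write $V(A)$ for the space associated with all subpatterns of $A$. It is a disjoint union of contractible spaces indexed by $G/U_A$.

Call an arrow of $A$ *indecomposable* if it is not a product of two arrows of $A$. These arrows generate $A$. So a pattern with $g$ indecomposable arrows has at most $2g$ vertices.

**Lemma 3.1.** *Suppose $A$ has $g$ indecomposable arrows, and put $\partial V(A)=\bigcup_{B\subsetneq A}V(B)$. Then $H_i(V(A),\partial V(A))=0$ for $i\ne g$.*

*Proof.* Every proper subpattern omits an indecomposable arrow. If $I$ is a set of indecomposable arrows, then $A\setminus I$ is a pattern. Taking the coefficients of the arrows in $I$ gives a surjective homomorphism $U_A\to\mathbf Z^I$ with kernel $U_{A\setminus I}$.

By Mayer–Vietoris, the relative homology is computed by the cubical complex with $\mathbf Z[G/U_{A\setminus I}]$ in degree $|I|$. This is a direct sum, indexed by $G/U_A$, of copies of
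$$\bigl(\mathbf Z[\mathbf Z]\longrightarrow\mathbf Z\bigr)^{\otimes g}.$$
Each factor is the augmentation map, placed in degrees $1$ and $0$. Its homology is free abelian and lies in degree $1$. Now apply the Künneth theorem. ∎

For a pattern $P$ and a family $\mathcal F$, let $Y(P,\mathcal F)$ be the following simplicial complex. Its vertex set is $U_P$. Its simplices are the finite subsets contained in a left coset of $U_B$, for some $B\in\mathcal F$ with $B\subseteq P$. The group $U_P$ acts on it by left multiplication.

**Lemma 3.2.** *Let $P=P_1\sqcup P_2$ be a partition of a pattern into two patterns. Suppose that for every $B\in\mathcal F$ contained in $P$, the pattern generated by $B\cup P_2$ lies in $\mathcal F$. Then:*

1. *Every element of $U_P$ is uniquely a product $u_1u_2$ with $u_i\in U_{P_i}$.*
2. *The inclusion $Y(P_1,\mathcal F)\to Y(P,\mathcal F)$ is a homotopy equivalence, with homotopy inverse $u_1u_2\mapsto u_1$.*
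3. *Right multiplication by an element of $U_{P_2}$ is a self-map of $Y(P,\mathcal F)$ homotopic to the identity.*

*Proof.* The ideal $(\mathbf ZP)^m$ is spanned by arrows. Split an element $y$ of it as $y_1+y_2$ with $y_i\in\mathbf ZP_i$. Then $1+y=(1+y_1)(1+y')(1+y_2)$ with $y'\in(\mathbf ZP)^{m+1}$. Iterating gives the factorization, which is unique because $U_{P_1}\cap U_{P_2}=1$.

Every simplex lies in a coset $gU_B$ with $B\in\mathcal F$ and $P_2\subseteq B\subseteq P$. The maps in (2) and (3) send this coset into itself. They are therefore simplicial and contiguous to the identity. ∎

## 4. Padded Patterns

Let $\mathcal P_r$ be the family of patterns on $[n]$ whose arrows all have length at most $r$. It is finite. Fix $r\ge2$, and for a family $\mathcal A\subseteq\mathcal P_r$ put
$$C(\mathcal A)=C_*\bigl(V(\mathcal A),\,V(\mathcal A\cap\mathcal P_{r-1})\bigr).$$
We write $C(A)$ when $\mathcal A$ consists of the subpatterns of $A$.

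Let $A\in\mathcal P_r$, and let $T$ be the set of targets of its arrows of length $r$. An arrow of $A$ that starts in $T$ must have length zero and end in $T$.

For a vertex $i$ of $A$, let $h(i)$ be the greatest length of an arrow of $A$ from $i$ to $T$, or $0$ if there is none. Thus $h$ vanishes on $T$. Let $M\subseteq[n]$ be disjoint from the vertices of $A$, and set $h=1$ on $M$.

The *padded pattern* $A[M]$ consists of $A$ and the following arrows, where $i$ is a vertex of $A$ or an element of $M$:

- **(a)** $we_{ij}$ with $j\in T$ and $1\le|w|\le h(i)$;
- **(b)** $we_{il}$ with $l\in M$ and $|w|<h(i)$, subject to $i<l$ if $i\in M$.

For example, take $\Lambda=\mathbf Z[t]$, $r=2$, $A=\{t^2e_{12}\}$ and $M=\{3\}$. Then
$$A[M]=\{te_{12},\ t^2e_{12},\ te_{32},\ e_{13},\ te_{13}\},$$
and the long arrow now factors through the padding index.

**Lemma 4.1.** *The set $A[M]$ is a pattern in $\mathcal P_r$. If $A\subseteq A'$ and $M\subseteq M'$, then $A[M]\subseteq A'[M']$ whenever both are defined.*

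*Proof.* From the definitions,
$$we_{i'i}\in A[M]\ \text{ and }\ h(i)\ge1\quad\Longrightarrow\quad h(i')\ge|w|+h(i).\tag{4.1}$$
Consider a nonzero product $\alpha\beta$. If $\beta$ has type (a) or (b), then (4.1) shows that $\alpha\beta$ has the same type. If $\beta\in A$ and $\alpha\notin A$, then $\alpha$ has type (a). In that case $\beta$ has length zero and ends in $T$, so $\alpha\beta$ has type (a). Thus $A[M]$ is a pattern, and its arrows have length at most $r$. The last assertion holds because $T$ and $h$ increase with $A$. ∎

**Theorem 4.2.** *We have $H_i(C(A[M]))=0$ for $i\le|M|$.*

If $T$ is empty, the complex is zero. So assume $T\neq\emptyset$. We first introduce a model that is suited to induction on $M$.

Let $Q$ be the set of vertices of $A$ outside $T$, and let $A^\circ$ consist of the arrows of $A$ with both endpoints in $Q$. Let $\Sigma$ be a finite set of new vertices. Define
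$$P(M,\Sigma)=A^\circ\ \cup\ \{we_{iz}: i\in Q,\ z\in M\cup\Sigma,\ |w|<h(i)\}\ \cup\ \{e_{lz}: l\in M,\text{ and } z\in\Sigma\text{ or }l<z\in M\}.$$
This is a pattern by (4.1), and none of its arrows starts in $\Sigma$. Call a subpattern *$\Sigma$-short* if it has no arrow of length $r-1$ ending in $\Sigma$. Let $Y(M,\Sigma)$ be the complex $Y(P(M,\Sigma),\mathcal F)$ for the family $\mathcal F$ of $\Sigma$-short patterns.

Suppose $M\ne\emptyset$. Put $l=\max M$, $M^-=M\setminus\{l\}$ and $Y=Y(M,\Sigma)$. There is a partition into patterns
$$P(M,\Sigma)=P(M^-,\Sigma\cup\{l\})\ \sqcup\ \{e_{ls}:s\in\Sigma\}.\tag{4.2}$$
Let $\Gamma\cong\mathbf Z^\Sigma$ be the group of the second pattern. We use four subcomplexes of $Y$:

- $Y_0$ is the full subcomplex on the group of $P(M^-,\Sigma\cup\{l\})$;
- $Y_1$ has the same vertices as $Y$, and is defined by the $\Sigma$-short subpatterns with no arrow of length $r-1$ ending at $l$;
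- $Z=Y_0\cap Y_1=Y(M^-,\Sigma\cup\{l\})$;
- $Z_0=Y(M^-,\Sigma)$.

A $\Sigma$-short pattern cannot contain both an arrow $e_{ls}$ and an arrow of length $r-1$ ending at $l$. Hence
$$Y=Y_1\cup\coprod_{\gamma\in\Gamma}\gamma Y_0,\qquad Y_1\cap\gamma Y_0=\gamma Z.\tag{4.3}$$

Lemma 3.2 gives two further facts.

**(i)** *The inclusion $Z_0\to Y_0$ is a homotopy equivalence. A homotopy inverse erases the off-diagonal entries of column $l$.* Indeed, in $P(M^-,\Sigma\cup\{l\})$ we may adjoin all arrows ending at $l$ to any $\Sigma$-short subpattern and it remains $\Sigma$-short.

**(ii)** *The inclusion $Z\to Y_1$ is a homotopy equivalence, and right multiplication by any $\gamma\in\Gamma$ is homotopic to the identity of $Y_1$.* Here we use (4.2). Adjoining the $e_{ls}$ to a pattern that defines $Y_1$ creates only arrows of length less than $r-1$, since $r\ge2$.

**Lemma 4.3.** *The inclusion $Y_0\to Y$ is null-homotopic.*

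*Proof.* By (i), it suffices to treat the inclusion $\iota\colon Z_0\to Y$. A vertex of $Z_0$ is a matrix $1+y$ in which row $l$, column $l$, and all rows indexed by $\Sigma$ vanish in $y$. For $s\in\Sigma$ define
$$\kappa_s(1+y)=1+y-ye_{ss},\qquad f_s(1+y)=1+y-ye_{sl},\qquad f'_s(1+y)=1+y-ye_{ss}-ye_{sl}.$$
So $\kappa_s$ erases column $s$ of $y$, $f_s$ copies its negative into column $l$, and $f'_s$ does both.

These maps are group homomorphisms, because rows $s$ and $l$ of $y$ vanish. If $B\subseteq P(M^-,\Sigma)$ is $\Sigma$-short, then $\kappa_s$ preserves $U_B$. The maps $f_s$ and $f_s'$ carry $U_B$ into the group of
$$B\cup\{we_{il}:we_{is}\in B\},$$
which is a $(\Sigma\cup\{l\})$-short pattern. We obtain simplicial maps $\kappa_s\colon Z_0\to Z_0$ and $f_s,f'_s\colon Z_0\to Z$.

Put $\gamma_s=1+e_{ls}$. Since $ye_{ls}=e_{ls}y=0$, we have
$$f_s(1+y)\,\gamma_s=\gamma_s\,f'_s(1+y).$$
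By (i), $f_s\simeq\iota$ and $f'_s\simeq\iota\kappa_s$ as maps into $Y$. By (ii), $f_s\simeq f_s\cdot\gamma_s$. Therefore
$$\iota\simeq\gamma_s\cdot(\iota\kappa_s).$$

Apply this once for each $s\in\Sigma$. The resulting map has image in a single left coset of $U_{P(M^-,\emptyset)}$. Every finite subset of this coset is a simplex of $Y$, so the map is null-homotopic. ∎

**Proposition 4.4.** *For every $\Sigma$, the complex $Y(M,\Sigma)$ is $(|M|-1)$-acyclic.*

*Proof.* We induct on $m=|M|$, for all $\Sigma$ at once. For $m=0$ the claim is that the complex is nonempty.

Let $m\ge1$ and $0\le i\le m-1$. By (4.3) and excision,
$$H_i(Y,Y_1)=\bigoplus_{\gamma\in\Gamma}H_i(\gamma Y_0,\gamma Z).$$
By induction $\widetilde H_{i-1}(Z)=0$, so $\bigoplus_\gamma\widetilde H_i(\gamma Y_0)$ surjects onto this group. The surjection factors through $\widetilde H_i(Y)$, so it is zero by Lemma 4.3 and translation. Thus $H_i(Y,Y_1)=0$.

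It follows from (ii) that $\widetilde H_i(Z)\to\widetilde H_i(Y)$ is onto. This map is also zero, because $Z\subseteq Y_0$. ∎

*Proof of Theorem 4.2.* The group $H_i(C(A[M]))$ is a direct sum of copies of $\widetilde H_{i-1}(Y(A[M],\mathcal P_{r-1}))$. We identify this complex, up to homotopy, with one of the models above.

Let $P_2\subseteq A[M]$ consist of the arrows of length zero ending in $T$, and let $P_1$ be its complement. Both are patterns. Every arrow starting in $T$ belongs to $P_2$, so adjoining $P_2$ to a subpattern creates no new nonempty words. Lemma 3.2 gives
$$Y(A[M],\mathcal P_{r-1})\simeq Y(P_1,\mathcal P_{r-1}).$$

No arrow of $P_1$ starts in $T$, and those ending in $T$ are exactly the arrows of type (a). Put $\Sigma=T\times\mathcal X$. Replace each such arrow $wxe_{ij}$, with last letter $x$, by $we_{i,(j,x)}$, and leave the other arrows unchanged. This is a bijection $P_1\to P(M,\Sigma)$ that preserves products. It matches the arrows of length $r$ with the arrows of length $r-1$ ending in $\Sigma$.

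Hence $Y(P_1,\mathcal P_{r-1})\cong Y(M,\Sigma)$, and Proposition 4.4 applies. ∎

## 5. Stability in the Word Length

We now combine generation on boundedly many indices with padding.

**Theorem 5.1.** *If $r\ge2$ and $n\ge3k$, then $H_k(V(\mathcal P_r),V(\mathcal P_{r-1}))=0$.*

*Proof.* Let $\mathcal S\subseteq\mathcal P_r$ be the family of patterns with at most $2k$ vertices. Build $\mathcal P_r$ from $\mathcal S\cup\mathcal P_{r-1}$ by adding patterns one at a time, in order of cardinality. This filters $C(\mathcal P_r)/C(\mathcal S)$ with quotients $C_*(V(A),\partial V(A))$, where each $A$ has more than $k$ indecomposable arrows. By Lemma 3.1, the map
$$H_k(C(\mathcal S))\to H_k(C(\mathcal P_r))\tag{5.1}$$
is onto. We show that it is zero.

For $A\in\mathcal S$, let $M(A)$ be the complement in $[n]$ of the vertex set of $A$. Then $|M(A)|\ge n-2k\ge k$. Form the double complexes
$$D_p=\bigoplus_{A_0\subsetneq\dots\subsetneq A_p}C(A_0),\qquad D'_p=\bigoplus_{A_0\subsetneq\dots\subsetneq A_p}C\bigl(A_0[M(A_p)]\bigr),$$
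with sums over chains in $\mathcal S$. The differential in $p$ is the alternating sum of the maps that omit one term of the chain. These maps are induced by inclusions. For $D'$ this follows from Lemma 4.1: omitting $A_0$ enlarges the pattern, and omitting $A_p$ enlarges the padding.

The augmentation $\operatorname{Tot}D\to C(\mathcal S)$ is a quasi-isomorphism. Indeed, the part belonging to a fixed simplex $\sigma$ is the chain complex of the poset $\{A\in\mathcal S:A\supseteq A(\sigma)\}$, which has a least element.

The composite $\operatorname{Tot}D\to C(\mathcal P_r)$ factors through $\operatorname{Tot}D'$. By Theorem 4.2, no $D'_p$ has homology in degrees at most $k$. Hence $H_k(\operatorname{Tot}D')=0$, and (5.1) is zero. ∎

**Corollary 5.2.** *If $n\ge3k$, then $C_*(V_n(\Lambda))$ is of type $FP_k$ over $\mathbf Z[E_n(\Lambda)]$.*

*Proof.* The space $V_n(\Lambda)$ is the union of the $V(\mathcal P_r)$. So Theorem 5.1 gives $H_i(V_n(\Lambda),V(\mathcal P_1))=0$ for $i\le k$.

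The space $V(\mathcal P_1)$ is covered by finitely many $V(A)$, and this cover is closed under intersection. Each $C_*(V(A))$ resolves $\mathbf Z[G/U_A]$, which is $FP_k$ because $U_A$ is finitely generated nilpotent. By Mayer–Vietoris, $C_*(V(\mathcal P_1))$ is $FP_k$. The result follows. ∎

The range $n\ge3k$ does not depend on the size of the alphabet. This is needed in the next section.

## 6. Finitely Generated Commutative Rings

The following is an associative version of André's step-by-step resolution [And].

**Lemma 6.1.** *Every finitely generated commutative ring $R$ admits a weak equivalence $\Lambda_\bullet\to R$ from a simplicial ring in which each $\Lambda_p$ is a free associative ring on finitely many generators.*

*Proof.* Given a simplicial ring and a class in $\pi_m$, we can attach an $(m+1)$-cell along a normalized cycle representing the class. In degree $p$ this freely adjoins one generator for each monotone surjection $\{0,\dots,p\}\to\{0,\dots,m+1\}$. Nothing changes in degrees at most $m$. So the lower homotopy groups are unchanged, and $\pi_m$ is replaced by a quotient in which the sub-bimodule generated by the class vanishes.

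By Hilbert's basis theorem, $R$ is finitely presented as an associative ring. Starting from a constant free ring, we therefore reach $\pi_0=R$ with finitely many cells.

Suppose that $\Lambda_\bullet$ is free of finite rank in each degree, with $\pi_0=R$ and $\pi_i=0$ for $0<i<m$, where $m\geq 1$. It suffices to show that $\pi_m\Lambda_\bullet$ is a finitely generated $R$-bimodule. We can then kill it with finitely many cells, and each simplicial degree changes only finitely often in this process.

We use derived tensor products of simplicial modules and their spectral sequences [Qui, II.6]. These respect the bimodule structures below by naturality. Let $I_\bullet$ be the kernel of $\Lambda_\bullet\to R$. It has no homotopy below degree $m$, and $\pi_mI_\bullet=\pi_m\Lambda_\bullet$. The triangle
$$I_\bullet\otimes^{\mathbf L}_{\Lambda_\bullet}R\to R\to R\otimes^{\mathbf L}_{\Lambda_\bullet}R$$
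gives isomorphisms of bimodules
$$\pi_{m+1}\bigl(R\otimes^{\mathbf L}_{\Lambda_\bullet}R\bigr)\cong\pi_m\bigl(I_\bullet\otimes^{\mathbf L}_{\Lambda_\bullet}R\bigr)\cong\pi_m\Lambda_\bullet.$$
The left side is computed by a first quadrant spectral sequence with $E^1_{pq}=\operatorname{Tor}^{\Lambda_p}_q(R,R)$. Since $R\otimes_{\mathbf Z}R$ is noetherian, it remains to show that these groups are finitely generated over it.

A free ring $\Lambda$ on $d$ generators has the bimodule resolution
$$0\to(\Lambda\otimes\Lambda)^d\to\Lambda\otimes\Lambda\to\Lambda\to0.$$
This reduces the claim to the groups $\operatorname{Tor}^{\mathbf Z}_q(R,R)$ for $q=0,1$. The case $q=0$ is clear. For $q=1$, write $R=S/J$ with $S$ a polynomial ring over $\mathbf Z$ in finitely many variables. Then $\operatorname{Tor}^{\mathbf Z}_1(R,R)$ is a submodule of $J\otimes R$, which is finitely generated over the noetherian ring $S\otimes R$. ∎

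*Proof of Theorem 1.2.* Put $G=E_n(R)$, choose $\Lambda_\bullet\to R$ as in Lemma 6.1, and set
$$C^{(p)}=\mathbf ZG\otimes_{\mathbf Z[E_n(\Lambda_p)]}C_*(V_n(\Lambda_p)).$$
The complexes $C_*(V_n(\Lambda_p))$ are free over their group rings, so each $C^{(p)}$ is $FP_k$ by Corollary 5.2. The total complex of $C^{(\bullet)}$ is then $FP_k$, because the columns with $p>k$ lie in total degrees greater than $k$.

We claim that this total complex is quasi-isomorphic to $C_*(V_n(R))$. In chain degree $q$, the complex $C^{(p)}$ is the free $\mathbf ZG$-module on $\bigcup_\prec U_\prec(\Lambda_p)^q$. So it is enough to show that
$$\bigcup_\prec U_\prec(\Lambda_\bullet)^q\longrightarrow\bigcup_\prec U_\prec(R)^q$$
is a homology equivalence for each $q$.

On each member of the union, this map of simplicial sets is a finite power of $\Lambda_\bullet\to R$, hence a weak equivalence. Both covers are finite, and $U_\prec\cap U_{\prec'}=U_{\prec\cap\prec'}$. Mayer–Vietoris proves the claim. ∎

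## 7. Finiteness Properties

*Proof of Theorem 1.1.* Put $G=E_n(R)$ and $C=C_*(V_n(R))$. By Theorem 1.2, $C$ is $FP_k$.

Since $n\ge\operatorname{sr}(R)+k$, the map $V_n(R)\to V_\infty(R)$ is an isomorphism on homotopy groups through degree $k-1$, and hence on homology through that degree. In particular, $G$ acts trivially on $H_j(C)$ for $j\le k-1$. As $V_\infty(R)$ is a connected loop space, Serre's finiteness theorem gives, for $m\le k$,
$$H_1(C),\dots,H_{m-1}(C)\text{ are finitely generated over }\mathbf Z\iff K_2(R),\dots,K_m(R)\text{ are finitely generated.}\tag{7.1}$$

*(3) implies (2).* We show by induction on $m\le k$ that $G$ is $FP_m$. Every group is $FP_0$. Suppose $G$ is $FP_{m-1}$. By (7.1) and Lemma 2.1, the modules $H_1(C),\dots,H_{m-1}(C)$ are $FP_{m-1}$. Hence the truncation $\tau_{\ge1}C$ is $FP_{m-1}$. The triangle $\tau_{\ge1}C\to C\to\mathbf Z$ shows that $\mathbf Z$ is $FP_m$.

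*(2) implies (3).* Let $2\le m\le k$, and suppose inductively that $K_i(R)$ is finitely generated for $2\le i<m$. By (7.1) and Lemma 2.1, $\tau_{\le m-2}C$ is $FP_k$. Therefore $\tau_{\ge m-1}C$ is $FP_{k-1}$, and $H_{m-1}(C)$ is a finitely generated $\mathbf ZG$-module. The action is trivial, so this group is finitely generated over $\mathbf Z$. By (7.1), $K_m(R)$ is finitely generated.

It is clear that (1) implies (2), and for $k=1$ the two conditions agree. Suppose $k\ge2$ and that (2) and (3) hold. The Steinberg group $St_n(R)$ is finitely presented for every finitely presented ring $R$ and every $n\ge4$ [KM]. In our range, the kernel of $St_n(R)\to G$ is $K_2(R)$, which is finitely generated. So $G$ is finitely presented. Being $FP_k$, it is of type $F_k$. ∎

*Proof of the corollaries.* Corollary 1.5 is immediate from Theorem 1.1.

For Corollary 1.4 we use classical results, for which see [Wei]. By theorems of Quillen, the $K$-groups of $\mathbf Z$ and $\mathbf F_q$ are finitely generated, and for regular noetherian $S$ we have
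$$K_i(S[t])=K_i(S),\qquad K_i(S[t^{\pm1}])=K_i(S)\oplus K_{i-1}(S).$$
So all $K_i(R)$ are finitely generated, and $SK_1(R)=0$. Since $\dim R\le d+1$, Theorem 1.1 applies. Stability for $K_1$ gives $SL_n(R)=E_n(R)$ for $n\ge\dim R+2$. Finally, type $F_k$ passes to subgroups of finite index.

For Corollary 1.3, put $k=\lfloor n/3\rfloor$. If $k\ge2$, then $n\ge3k\ge k+3$ and Corollary 1.4 applies. The case $k=1$ is [Su1], and the upper bound is [BMW]. ∎

## 8. Further Questions

1. Is the finiteness length of $SL_n(\mathbf Z[t])$ exactly $n-2$? If Corollary 5.2 held for $n\ge k+2$, the argument of Section 7 would give the lower bound $n-3$.
2. Does Theorem 1.1 have an analogue for symplectic and orthogonal groups, with hermitian $K$-theory in condition (3)?
3. The homotopies in Lemma 4.3 are explicit. Do they give useful bounds on the higher filling functions of $SL_n(\mathbf Z[t_1,\dots,t_d])$?
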